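\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cw}{\mathsf{c}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\begin{document}

\begin{center}
{\LARGE\bf The Luther--Peschel exponent of the XXZ chain}

\vspace{5mm}
Claude. Autonomous unpublished manuscript
\end{center}

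\begin{abstract}
This work proves, up to multiplicative constants, the power law predicted by Luther and Peschel for the transverse two-point function of the XXZ spin-$1/2$ chain in zero field. For every anisotropy $-1/2\le\Delta<1$, the ground state correlation at distance $r$ is of order $r^{-\eta}$, with $\eta=1-\arccos(\Delta)/\pi$, uniformly in the volume. The exponent is extracted from the large-volume behaviour of the form factors between the ground states of consecutive spin sectors. An inequality for stable polynomials then controls all other intermediate states, so that no hypothesis on bound states or on the convergence of a series is needed.
\end{abstract}

\section*{Introduction}

In 1975, Luther and Peschel \cite{LP} predicted that the transverse spin correlation of the massless XXZ chain decays as a power of the distance, with an exponent that varies continuously with the anisotropy $\Delta$. This became one of the standard examples of Luttinger liquid behaviour, and the amplitude was later conjectured by Lukyanov and Zamolodchikov \cite{LZ}.

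At the free fermion point $\Delta=0$ the power law is a theorem of McCoy \cite{McCoy}. For small $\Delta$, Benfatto and Mastropietro \cite{BM} treated the longitudinal correlation, which is local in the fermions, whereas the transverse one is not. Much has been learnt recently from the six-vertex model. Its height function converges to the Gaussian free field \cite{DKLM,OAI}. At the isotropic point $\Delta=1$ this determines, up to an $o(1)$, the arm exponents of the associated random-cluster model \cite{q4}. The transverse spin operator, however, creates a dislocation and is not a function of the heights. For $-1/2\le\Delta<1$ and $\Delta\neq0$, the best result that I know of is due to Ryan \cite{Ryan}, who bounds the correlation above and below by two powers with unspecified exponents.

The Bethe Ansatz offers another route. In \cite{KKMST}, the critical exponents are read off from the way form factors scale with the volume. Kozlowski \cite{Koz} analysed this scaling at non-zero magnetic field. His method expresses the products over Bethe roots through the counting and shift functions, and compares the remaining determinants with Fredholm determinants on the Fermi zone. Two obstacles separate it from the Luther--Peschel prediction. First, in zero field the Fermi zone grows with the volume; form factors in this regime were computed, without control of the remainders, in \cite{KK}. Second, a correlation function is a sum over all the intermediate states, and the derivations based on such sums rest on unproved assumptions.

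The goal of this paper is to remove both obstacles when $-1/2\le\Delta<1$. The method of \cite{Koz} is adapted to zero field, but only for the ground states of consecutive spin sectors. These states turn out to suffice. A triangle inequality shows that the square root of the two-point function changes by at most one such form factor from a sector to the next, and in a sector of large spin it decays quickly. The inequality comes from the theory of stable polynomials \cite{COSW,Wagner}. It is a relative of the Lee--Yang theorem of Suzuki and Fisher \cite{SF} and of the closure properties of six-vertex weights found in \cite{CLL}. The last step, which compares different volumes, uses the percolation representation of \cite{Lis,GP,GL} and the circuit estimate of \cite{DKMO}.

Section \ref{S1} states the result. Section \ref{S2} lists the kernels that are used, and Section \ref{S3} studies the counting functions. The form factors are estimated in Section \ref{S4}. Section \ref{S5} deals with the other intermediate states and Section \ref{S6} with the dependence on the volume. The theorem is proved in Section \ref{S7}. Appendix \ref{App} evaluates a Wiener--Hopf determinant.

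\section{The model and the main result}\label{S1}

\subsection{The model}

Let $L=2n$ and consider, with periodic boundary conditions,
\[
H=\sum_{j=0}^{L-1}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big),\qquad \Delta=\cos\zeta,\qquad 0<\zeta\le\frac{2\pi}{3}.
\]
The ground state is unique and has $n$ down spins \cite{AL}. Expectations in it are denoted by $\langle\cdot\rangle_L$.

After conjugation by $\prod_j\sigma^z_{2j}$, the off-diagonal entries of $H$ are non-positive. In the sector $s$, which has $n-s$ down spins, the lowest eigenvalue is then simple, with a positive normalised eigenvector $\Psi_s$. The conjugated Hamiltonian commutes with the transfer matrix $T$ of the six-vertex model with weights
\[
\mathsf a=\mathsf b=1,\qquad \cw=2\cos(\zeta/2)\in[1,2),
\]
see \cite{Baxter}. The matrix $T$ is symmetric and primitive on each sector. Hence $T\Psi_s=\Lambda_s\Psi_s$, where $\Lambda_s$ is its Perron--Frobenius eigenvalue there. Set
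\[
\FF_s=\langle\Psi_{s+1},\sigma^+_0\Psi_s\rangle,\qquad \gamma_s=\ln\frac{\Lambda_s}{\Lambda_{s+1}},\qquad
g_L(x,y)=\big\langle\Psi_0,\sigma^-_x(T/\Lambda_0)^{y}\sigma^+_0\Psi_0\big\rangle .
\]
Then $(-1)^r\langle\sigma^x_0\sigma^x_r\rangle_L=2g_L(r,0)$ for $0<r<L$.

\subsection{The main result}

\begin{theorem}\label{main}
Let $-1/2\le\Delta<1$ and $\eta=1-\zeta/\pi$. There are constants $0<C_1<C_2$, depending only on $\Delta$, such that for all even $L$ and all $1\le r\le L/2$,
\[
C_1\,r^{-\eta}\;\le\;(-1)^r\langle\sigma^x_0\sigma^x_r\rangle_L\;\le\;C_2\,r^{-\eta}.
\]
\end{theorem}

The limit $L\to\infty$ exists \cite{Ryan}, so the same bounds hold for the infinite chain. Summing over $r$ shows that the transverse structure factor at momentum $\pi$ is of order $L^{\zeta/\pi}$.

\subsection{Notations}

The relation $A\lesssim B$ means $A\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Constants may depend on $\zeta$ and, unless stated otherwise, on $s$. They never depend on $L$. In Sections \ref{S3} and \ref{S4}, $s\ge0$ is fixed and $L$ is large. I write $\kappa=\pi/\zeta\ge3/2$ and $\widehat k(\om)=\int k(x)e^{\ii\om x}\dd x$. Given a measure $\m$, $k_\m$ is the operator with kernel $k(x-y)$ on $L^2(\m)$. For the Lebesgue measure on an interval $I$, it is denoted by $k_I$.

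\section{The kernels}\label{S2}

Let $\vartheta(x|a)=\pi^{-1}\arctan(\tanh x\cot a)$, so that $\arg\sinh(x+\ii a)=\pi/2-\pi\vartheta(x|a)$. Define
\[
K(x)=\vartheta'(x|\zeta),\qquad J(x)=-\frac1\pi\,\Im\frac1{\sinh(x+\ii\zeta)}=\frac{\sin\zeta\,\cosh x}{\pi(\sinh^2x+\sin^2\zeta)},
\]
and let $R$ solve $R+K*R=K$ on $\R$. Then
\[
\widehat K=\frac{\sinh\frac{(\pi-2\zeta)\om}2}{\sinh\frac{\pi\om}2},\qquad
\widehat J=\frac{\cosh\frac{(\pi-2\zeta)\om}2}{\cosh\frac{\pi\om}2},\qquad
\widehat R=\frac{\sinh\frac{(\pi-2\zeta)\om}2}{2\sinh\frac{(\pi-\zeta)\om}2\,\cosh\frac{\zeta\om}2}.
\]
The function $J$ is a probability density which decreases on $\R_+$. Both $K$ and $R$ have the sign of $\pi-2\zeta$, and
\[
\|K\|_1=|1-2\zeta/\pi|<1,\qquad \|R\|_1\le1/2 .
\]
The function $|R|$ is even and decreasing on $\R_+$. Indeed, this property is stable under convolution, and it holds for the inverse transforms of $1/\cosh$ and of $\sinh a\om/\sinh b\om$, $0<a<b$. For $\zeta\le\pi/2$ one has $\widehat R\le(1+e^{\zeta|\om|})^{-1}$, whence
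\begin{equation}\label{R0}
\|R'\|_1=2R(0)\le\frac{2\ln2}{\pi\zeta}<\frac{0.45}{\zeta}.
\end{equation}
In all cases, $R$ and its derivatives are holomorphic and $O(e^{-|x|})$ on $|\Im x|\le\zeta/4$.

The odd solution of $X+K*X=L\vartheta(\cdot|\zeta/2)$ is given by
\[
X'(x)=\frac{L}{2\zeta\cosh\kappa x},\qquad t(x):=\frac n2-X(x)=\frac L\pi\arctan e^{-\kappa x}.
\]
For $x\geq0$ it satisfies
\begin{equation}\label{tail}
2t(x)/\zeta\le X'(x)\le\kappa\, t(x).
\end{equation}

\section{The counting functions}\label{S3}

\subsection{The ground state roots}

Let $m=n-s$. Given real numbers $x_1,\dots,x_m$, put
\[
\xi(x)=L\vartheta(x|\zeta/2)-\sum_j\vartheta(x-x_j|\zeta),\qquad Y=\xi+\frac{m+1}2 .
\]
The Bethe equations read $Y(x_j)=j$. Let $N(x)=\#\{j:x_j\le x\}-m/2$ and $B=N-\xi$. The sum in the definition of $\xi$ equals $K*N$, so that
\begin{equation}\label{NLIE}
\xi=X-u,\qquad u=R*B .
\end{equation}

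\begin{prop}\label{roots}
Up to the conjugation of Section \ref{S1}, $\Psi_s$ is proportional to the Bethe vector of a symmetric solution $x_1<\dots<x_m=q_s$. With constants independent of $s$:
\begin{itemize}
\item[i)] $(1+s)/4\le t(q_s)\le1+s$;
\item[ii)] $-1-s\le B\le1/2$ on $\R_+$ and, if $s\ge1$, $B\le t-s/4$ on $(q_s,\infty)$;
\item[iii)] if $t(|x|)\ge\max(1,s)/4$, then $\xi'(x)\asymp X'(x)$, and $|\xi''|+|\xi'''|\lesssim X'(x)$ on a disc of fixed radius around $x$.
\end{itemize}
\end{prop}

\Proof Consider first any symmetric increasing solution such that $\xi'\ge0$ on $[-q_s,q_s]$. Then $B$ is odd, $|B|\le1/2$ on this interval, and
\begin{equation}\label{out}
B=t-\frac s2+u\quad\text{on }(q_s,\infty),\qquad t(q_s)=\frac{1+s}2-u(q_s),\qquad B(+\infty)=\frac{-s}{2(1-\int R)} .
\end{equation}
Let $b_\pm=\sup_{x>0}(\pm B)$. For $x>0$ one has $u(x)=\int_0^\infty[R(x-y)-R(x+y)]B(y)\dd y$. This kernel has the sign of $R$ and mass at most $1/2$.

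Suppose that $\zeta\le\pi/2$. Then $-b_-/2\le u\le b_+/2$ on $\R_+$, and \eqref{out} gives $b_-\le\max(1/2,s)$. If $b_+>1/2$, the supremum is reached at some $y>q_s$, where $t(y)\ge(b_++s)/2$. By \eqref{R0} and \eqref{tail}, $X'\ge(b_++s)/\zeta>|u'|$ on $[0,y]$. Thus $\xi$ increases on $[q_s,y]$ and $B(y)<1/2$, a contradiction. Hence $b_+\le1/2$ and $u\le1/4$ on $\R_+$, which proves i) and ii). On the set described in iii), \eqref{R0} and \eqref{tail} give $|u'|\le0.9X'$.

Suppose that $\zeta>\pi/2$. Then $K<0$, so $\xi$ increases on $\R$. Therefore $b_+\le1/2$, $b_-\le\max(1,s)/2$ and $-1/4\le u\le\max(1,s)/4$ on $\R_+$. Again i) and ii) follow. Since $|N-X|\lesssim1+s$, \eqref{tail} shows that a point $x$ as in iii) has $\gtrsim X'(x)$ roots within a sufficiently large fixed distance. Thus $\xi'(x)\ge\sum_j|K(x-x_j)|\gtrsim X'(x)$.

In both cases the derivatives of $u$ are $O(1+s)$ near $\R$, which gives the upper bounds in iii).

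It remains to construct the solution. This is done by continuation in $\zeta$, as in \cite{YY,DKKMT}. At $\zeta=\pi/2$ the solution is explicit and gives the free fermion ground state. As long as $\xi'\ge0$ on $[-q_s,q_s]$, the above shows that $\xi'>0$ there and that the roots stay bounded. The roots stay distinct because $Y(x_j)=j$. The Jacobian $\xi'(x_j)\delta_{jk}+K(x_j-x_k)$ is positive definite: for $\zeta\le\pi/2$ because $\widehat K\ge0$, and for $\zeta>\pi/2$ by diagonal dominance. The solution therefore extends continuously to every $\zeta$ in the range, and it is symmetric by local uniqueness. By the norm formula \eqref{norm} below, its Bethe vector never vanishes. Since the lowest eigenvalue of the sector is always simple, this continuous family of eigenvectors consists of ground states. \qed

\subsection{The shift function}

From now on, $\la_1<\dots<\la_{m+1}$ are the roots of the sector $s$ and $\mu_1<\dots<\mu_m$ those of the sector $s+1$, so that $m=n-s-1$. The subscripts $\la$ and $\mu$ distinguish the associated functions. Put
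\[
q=q_s,\qquad I=[-q,q],\qquad \delta(x)=q-|x|,\qquad F=\xi_\la-\xi_\mu=K*(N_\mu-N_\la).
\]
By Proposition \ref{roots},
\begin{equation}\label{scale}
e^{\kappa q}\asymp L,\qquad\text{and}\qquad \xi_\la'\asymp\xi'_\mu\asymp e^{\kappa\delta}\quad\text{on }I .
\end{equation}

\begin{lemma}\label{shift}
One has $\la_j<\mu_j<\la_{j+1}$ and $|F|\le\|K\|_1/2<1/2$. On $I$, $|F|+|F'|\lesssim e^{-\delta}$. For either set of roots and $f\in C^1(I)$,
\begin{equation}\label{quad}
\Big|\int_IBf\Big|+\Big|\sum_j\frac{f(x_j)}{\xi'(x_j)}-\int_If\Big|\lesssim\int_I\big(|f|+|f'|\big)e^{-\kappa\delta}.
\end{equation}
\end{lemma}

\Proof The roots interlace at $\zeta=\pi/2$. As long as they do, $|N_\mu-N_\la|=1/2$, and the first bound on $F$ holds. A collision $\la_a=\mu_j$ would give $F(\la_a)=a-j-1/2$, which is impossible. So interlacing persists.

It follows that $B=1/2-\{Y\}$ on all of $I$ for both sets of roots, where $\{\cdot\}$ is the fractional part. This periodic function of $Y$ has a bounded primitive, and an integration by parts bounds the first term of \eqref{quad}. The second term is $|\int_I(f/\xi')\dd B|$, and is bounded by an integration by parts as well. Finally, $F=R*(B_\mu-B_\la)$. Apply \eqref{quad} on $I$, and use the boundedness of $B$ outside $I$. \qed

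The signed measure $\nu=\sum_a\delta_{\la_a}-\sum_j\delta_{\mu_j}$ satisfies
\begin{equation}\label{nu}
\nu(f)=\frac{f(q)+f(-q)}2-\int_I(N_\la-N_\mu)f',\qquad\text{so that}\qquad|\nu(f)|\le\sup_I|f|+\int_I|f'| .
\end{equation}

\subsection{The eigenvalues of the transfer matrix}

Let $Q(v)=\prod_j\sinh(v-x_j)$, $a(v)=\sinh^L(v+\ii\zeta/2)$ and $d(v)=\sinh^L(v-\ii\zeta/2)$. The eigenvalue of the transfer matrix with spectral parameter $v$ is
\begin{equation}\label{tau}
\tau(v)=\frac{a(v)Q(v-\ii\zeta)+d(v)Q(v+\ii\zeta)}{Q(v)}=a(v)\frac{Q(v-\ii\zeta)}{Q(v)}\big(1-e^{2\ii\pi Y(v)}\big),
\end{equation}
and $\Lambda_s=|\tau_\la(0)|/\sin^L(\zeta/2)$. With $V=Q_\la/Q_\mu$, define
\begin{equation}\label{gdef}
\g(v)=\ln\Big|\frac{\tau_\mu(v)}{\tau_\la(v)}\Big|=\ln\bigg|\frac{V(v)}{\sqrt{V(v+\ii\zeta)V(v-\ii\zeta)}}\cdot\frac{\sin\pi Y_\mu(v)}{\sin\pi Y_\la(v)}\bigg| .
\end{equation}

\begin{prop}\label{gaps}
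On $I$ one has $|\g|+|\g'|\lesssim e^{-\kappa\delta}$. In particular $|\gamma_s|\lesssim1/L$. Moreover, for every $M$ there exists $S$ such that $\max_{0\le s<S}\gamma_s\ge M/L$ for all large $L$.
\end{prop}

\Proof Consider the rectangle $|\Re v|\le q+\epsilon'$, $|\Im v|\le\epsilon$, with $\epsilon'\le\epsilon<\zeta/4$. By Proposition \ref{roots}, one can choose $\epsilon$ independently of $s$ so that $\Re\,\xi'(v)\gtrsim X'(\Re v)$ there for both sets of roots. Both functions $Y$ are then injective on the rectangle. By Lemma \ref{shift}, for small $\epsilon'$ they take integer values only at the roots, and stay away from the integers on the vertical sides. Hence $\g$ is harmonic on the rectangle. It is bounded on the vertical sides, by \eqref{gdef} and \eqref{nu}.

Let $v=x+\ii\epsilon$, and consider the sector $\sigma\in\{s,s+1\}$. The logarithm of the last factor in \eqref{tau} is $O(1/X'(x))$. The function $\phi(y)=\ln|\sinh(v-y-\ii\zeta)/\sinh(v-y)|$ satisfies
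\[
\phi(y)-R*\phi(y)=\ln\big|\coth\tfrac\kappa2(v-y)\big| ,
\]
since both sides have the Fourier transform $\pi e^{\ii\om x}\sinh[(\zeta/2-\epsilon)\om]/[\om\cosh(\zeta\om/2)]$. As $N=X+B-R*B$, it follows that
\[
\ln|\tau(v)|=\ln|a(v)|+\int\phi X'+\Re\int_\R\frac{\kappa B(y)\,\dd y}{\sinh\kappa(y-v)}+O\Big(\frac{e^{\kappa|x|}}L\Big).
\]
On $|y|\le q_\sigma$, integrate by parts twice, using the periodic primitives of $1/2-\{Y\}$ of mean zero. The contribution of this interval is
\[
\lesssim\frac{e^{-\kappa|q_\sigma-|x||}}{X'(q_\sigma)}+\int_{-q_\sigma}^{q_\sigma}\frac{e^{-\kappa|y-x|}}{X'(y)^2}\dd y\lesssim\frac{e^{\kappa|x|}}L .
\]
Let $A_\sigma(v)$ be the integral over $|y|>q_\sigma$. On both horizontal sides one obtains
\begin{equation}\label{horiz}
\big|\g-\Re(A_{s+1}-A_s)\big|\le Ce^{\kappa|x|}/L,\qquad C\text{ independent of }s .
\end{equation}
There, $|A_\sigma|\lesssim e^{\kappa|x|}/L$ as well. Comparison with the harmonic function $\Re\cosh\kappa v$ gives $|\g|\lesssim e^{\kappa|x|}/L$ on the whole rectangle. The bound on $\g'$ follows by harmonicity, and $\gamma_s=-\g(0)$.

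The function in \eqref{horiz} is harmonic and bounded for $|x|\le q_{s+1}-1$. Comparing it with a combination of $L^{-1}\Re\cosh\kappa v$ and $L^{-2}\Re\cosh2\kappa v$ shows that, for large $L$, its value at $0$ is at most $C'/L$ in modulus, with $C'$ independent of $s$. Therefore
\[
\sum_{s<S}\gamma_s\ge A_0(0)-A_S(0)-C'S/L .
\]
For $y\ge q_S$ one has $\dd y/\sinh\kappa y\asymp|\dd t|/L$. By Proposition \ref{roots}, $B\le1/2$ there, and $B\le-S/8$ where $t\le S/8$. Thus $A_S(0)\le(C''S-cS^2)/L$, with $c>0$ and $C''$ independent of $S$. Since $|A_0(0)|\lesssim1/L$, the last claim follows by taking $S$ large. \qed

\section{The form factors}\label{S4}

\subsection{A representation suited to large volumes}

Introduce the positive measures
\[
\m_\la=\sum_a\frac{\delta_{\la_a}}{\xi'_\la(\la_a)},\qquad \m_\mu=\sum_j\frac{\delta_{\mu_j}}{\xi'_\mu(\mu_j)},\qquad \m=e^{\g}\,\m_\mu ,
\]
and the functions
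\[
\h(x)=\Im V(x+\ii\zeta)=|V(x+\ii\zeta)|\cos\pi F(x),\qquad \beta(x)=\Re\frac1{\sinh(x+\ii\zeta/2)} .
\]

\begin{prop}\label{rep}
On the support of $\m$,
\begin{equation}\label{super}
(1-J_\m)\h=\sin\zeta\,\cosh .
\end{equation}
In particular $\|J_\m\|<1$. Furthermore,
\begin{equation}\label{FF}
\FF_s^2=4\,\Sigma^2\;e^{\nu(\g-\ln(2\cos\pi F))}\,\frac{\det^2(1-J_\m)}{\det(1+K_{\m_\la})\det(1+K_{\m_\mu})},
\end{equation}
where
\[
\Sigma=\cos\frac\zeta2+\frac{\sin\zeta}\pi\int\beta\cdot(1-J_\m)^{-1}[\sinh]\;\dd\m .
\]
\end{prop}

\Proof Let $r_j$ be the residue of $V$ at $\mu_j$, and $w_a$ that of $W=1/V$ at $\la_a$. Since $Y_\la-Y_\mu=F+1/2$, evaluating \eqref{gdef} at the roots gives
\begin{equation}\label{res}
|r_j|=\frac{e^{\g}\,\h}{\pi\xi'_\mu}(\mu_j),\qquad |w_a|=\frac{e^{-\g(\la_a)}\cos\pi F(\la_a)}{\pi\xi'_\la(\la_a)\,|V(\la_a+\ii\zeta)|}.
\end{equation}
By symmetry of the roots, $V(v)=\sinh v+\sum_jr_j/\sinh(v-\mu_j)$. By interlacing, $r_j<0$. Taking the imaginary part at $v=x+\ii\zeta$ gives \eqref{super}. As $J$ and $\h$ are positive, $\|J_\m\|<1$.

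Three classical formulae are needed. Put $P_\la=\prod_{a,b}|\sinh(\la_a-\la_b+\ii\zeta)|$ and $D_\la=\prod_{a<b}|\sinh(\la_a-\la_b)|$. The norm of a Bethe vector is \cite{Korepin}
\begin{equation}\label{norm}
\langle\la|\la\rangle=\frac{P_\la}{D_\la^2}\,\det(1+K_{\m_\la})\prod_a2\pi\xi'_\la(\la_a)\,|d(\la_a)|^2 .
\end{equation}
Its scalar product with the vector built on arbitrary parameters $v_0,\dots,v_m$ is \cite{Slavnov,KMT}
\[
|\langle\la|v\rangle|=\prod_a|d(\la_a)|\cdot\frac{|\det[\partial_{\la_a}\tau_\la(v_k)]|}{|\det[1/\sinh(v_k-\la_a)]|}.
\]
Finally \cite{KMT}, $|\langle\la|\sigma^-_0|\mu\rangle|=|\langle\la|v\rangle|/|a(\ii\zeta/2)|$ for $v_0=\ii\zeta/2$ and $v_k=\mu_k$, $k\geq1$.

Let $t_a^\pm(v)=\coth(v-\la_a)-\coth(v\pm\ii\zeta-\la_a)$. Cauchy's determinant and the Bethe equations for $\mu$ give
\[
|\langle\la|\sigma_0^-|\mu\rangle|=\prod_a|d(\la_a)|\prod_j|d(\mu_j)|\cdot\frac{P_\mu\,|V(\ii\zeta/2)|}{D_\la D_\mu}\,|\det\Omega| ,
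\]
where $\Omega_{a0}=t_a^-(\ii\zeta/2)$ and $\Omega_{ak}=V(\mu_k+\ii\zeta)t^+_a(\mu_k)-V(\mu_k-\ii\zeta)t^-_a(\mu_k)$.

Let $\chi_0=\cosh$, $\chi_j=1/\sinh(\cdot-\mu_j)$ and $\Gamma_{ja}=w_a\chi_j(\la_a)$. A limit of Cauchy's determinant, together with $\sum\la_a=\sum\mu_j=0$, gives $|\det\Gamma|=D_\mu/D_\la$. The function $W\chi_j$ is $\ii\pi$-periodic and bounded at infinity, and its poles are the $\la_a$. Its expansion in partial fractions yields
\[
\sum_a\Gamma_{ja}\,t^\pm_a(v)=(W\chi_j)(v)-(W\chi_j)(v\pm\ii\zeta).
\]
Since $W$ is odd, it follows that
\[
\Gamma\Omega=\begin{pmatrix}2W(\ii\zeta/2)\cos(\zeta/2)&-2\ii\sin\zeta\,\sinh\mu_k\\[1mm]
-2W(\ii\zeta/2)\,\beta(\mu_j)&-2\ii\pi\big[\delta_{jk}/\m(\{\mu_j\})-J(\mu_j-\mu_k)\big]\end{pmatrix}.
\]
The Schur complement of the lower right block is $2W(\ii\zeta/2)\Sigma$. Therefore
\[
\FF_s^2=4\Sigma^2\,\frac{P_\mu D_\la^2}{P_\la D_\mu^2}\cdot\frac{\prod_j\big(2\h(\mu_j)/r_j\big)^2}{\prod_a2\pi\xi'_\la(\la_a)\prod_j2\pi\xi'_\mu(\mu_j)}\cdot\frac{\det^2(1-J_\m)}{\det(1+K_{\m_\la})\det(1+K_{\m_\mu})}.
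\]
Now
\[
\frac{P_\la}{P_\mu}=\prod_a|V(\la_a+\ii\zeta)|\prod_j|V(\mu_j+\ii\zeta)|,\qquad \frac{D_\la^2}{D_\mu^2}=\frac{\prod_j|r_j|}{\prod_a|w_a|}.
\]
By \eqref{res}, each $\mu_j$ then contributes the value of $2e^{-\g}\cos\pi F$, and each $\la_a$ that of its inverse. This is \eqref{FF}. \qed

\subsection{The large-volume behaviour}

\begin{lemma}\label{dets}
One has $\det(1-J_\m)\asymp\det(1-J_I)$ and $\det(1+K_{\m_\la})\asymp\det(1+K_{\m_\mu})\asymp\det(1+K_I)$.
\end{lemma}

\Proof Up to a sign, each kernel is positive definite. It can thus be written as $\pm\langle e_x,e_y\rangle$, with $e_x$ and $\partial_xe_x$ bounded in $L^2(\R)$. For a measure $\mathfrak n$, the determinant equals $\det(1\pm A_{\mathfrak n})$, where $A_{\mathfrak n}=\int e_x\otimes e_x\,\dd\mathfrak n$. Its logarithm is concave in $\mathfrak n$, with gradient $\pm\varrho$, where
\[
\varrho(x)=\langle e_x,(1\pm A_{\mathfrak n})^{-1}e_x\rangle .
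\]
The difference of the two logarithms thus lies between the integrals of the two gradients against the difference of the measures. All three discrete measures satisfy the quadrature bound \eqref{quad}; for $\m$ this uses Proposition \ref{gaps}. As $\kappa>1$, it suffices to show that $|\varrho|+|\varrho'|\lesssim e^\delta$ on $I$, both for the discrete and for the Lebesgue measure.

\emph{The kernel $J$.} Apply \eqref{nu} to $f(y)=\ln|\sinh(x-y+\ii\zeta)|$, with $N_\la-N_\mu=F+B_\la-B_\mu$. Lemma \ref{shift} gives
\begin{equation}\label{hsize}
\h\asymp e^q\quad\text{on }I .
\end{equation}
Hence \eqref{super} implies $(1-J_\m)^{-1}e^{-\delta}\lesssim1$. The same holds for $J_I$, because $(1-J_I)1\gtrsim e^{-\delta}$. Now $J(x-y)+|J'(x-y)|\lesssim e^{\delta(y)}e^{-\delta(x)}$, and the Neumann series has positive terms. This gives the bound on $\varrho$ and $\varrho'$.

\emph{The kernel $K$.} Here the inverse is uniformly bounded. This is clear when $\zeta\le\pi/2$, and for the Lebesgue measure. Let $\zeta>\pi/2$, let $\mathfrak n$ be $\m_\la$ or $\m_\mu$, and put $f=\min(\xi',M)$ with $M$ a large constant. At a root where $\xi'\ge M$, \eqref{quad} gives $|K|_{\mathfrak n}f\le M|K|_{\mathfrak n}1\le f/2$, since $\|K\|_1\le1/3$. Any other root lies within a bounded distance of a root where $\xi'\ge2M$. As $|K|_{\mathfrak n}\xi'\le\xi'$, one has there $|K|_{\mathfrak n}f\le f-c$ with $c>0$. So $\|K_{\mathfrak n}\|$ stays away from $1$. \qed

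\begin{lemma}\label{Sigma}
One has $\Sigma\asymp e^q/q$.
\end{lemma}

\Proof Let $\psi=e^{-q}(1-J_\m)^{-1}[\sinh]$. On odd functions, $J_\m$ acts through the kernel $J(x-y)-J(x+y)$, which is positive for $x,y>0$. By \eqref{super} and \eqref{hsize}, $e^{-q}\sinh x\le\psi(x)\lesssim1$ at the positive roots.

Put $f_\pm(x)=x/q\mp e^{-q/2}\sinh(x/2)$. By \eqref{quad}, the odd function $J*f_\pm-J_\m f_\pm$ and its derivative are $O(e^{-\delta})$ on $I$. Hence, for $0\le x\le q$,
\[
(1-J_\m)f_\pm=\pm c\,e^{-q/2}\sinh(x/2)+O(e^{-q}\sinh x),\qquad c=\widehat J(\ii/2)-1>0 .
\]
For a large constant $A$ and $0\le x\le q-A$, this gives $(1-J_\m)f_-\le0$ and $(1-J_\m)f_+\ge e^{-q}\sinh x$. On $[q-A,q]$ one has $f_\pm\asymp\psi\asymp1$. The maximum principle yields $f_-\lesssim\psi\lesssim f_+$, so $\psi(x)\asymp x/q$ at all positive roots. The function $\beta$ is odd, and it is positive and exponentially decaying on $\R_+$. Thus $\int\beta\psi\,\dd\m\asymp1/q$. \qed

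\begin{prop}\label{FFsize}
For every fixed $s\ge0$, $\FF_s^2\asymp L^{-\eta}$.
\end{prop}

\Proof The exponential in \eqref{FF} is of order one, by \eqref{nu}, Lemma \ref{shift} and Proposition \ref{gaps}. The symbol $1+\widehat K$ is positive, and $K$ is smooth and exponentially decaying. The Kac--Akhiezer theorem \cite{BS} therefore gives $\ln\det(1+K_I)=\frac q\pi\int\ln(1+\widehat K)+O(1)$. Lemma \ref{WH} gives $\ln\det(1-J_I)=\frac q\pi\int\ln(1-\widehat J)+\ln q+O(1)$. Moreover,
\[
\int_\R\ln\frac{1-\widehat J}{1+\widehat K}=\int_\R\ln\Big(\tanh\frac{\zeta\om}2\,\tanh\frac{\pi\om}2\Big)\dd\om=-\frac\pi2(\kappa+1).
\]
By Lemmata \ref{dets} and \ref{Sigma}, $\FF_s^2\asymp(e^q/q)^2\,q^2e^{-(\kappa+1)q}=e^{-\eta\kappa q}$. Conclude with \eqref{scale}. \qed

\section{Analysis of the other intermediate states}\label{S5}

A \emph{source} is an edge whose two halves point away from its midpoint, and a \emph{sink} is one whose halves point towards it. On vertical edges they represent $\sigma^+$ and $\sigma^-$.

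Consider the six-vertex model on a finite graph, possibly with dangling half-edges carrying fixed arrows. At such a half-edge, inserting a source means turning an outgoing arrow into an incoming one, and inserting a sink means the reverse. Let $x_1,x_2$ be positions for sources and $y_1,y_2$ positions for sinks, all distinct. Write $Z(\cdots)$ for the partition function with the indicated insertions.

\begin{prop}\label{triangle}
Each of the following three numbers is at most the sum of the other two:
\[
\sqrt{Z(\emptyset)Z(x_1,x_2,y_1,y_2)},\qquad\sqrt{Z(x_1,y_1)Z(x_2,y_2)},\qquad\sqrt{Z(x_1,y_2)Z(x_2,y_1)} .
\]
\end{prop}

\Proof Call a polynomial stable if it is zero, or if it does not vanish when all its variables lie in the upper half-plane. Stability is preserved by products, differentiation, positive rescaling of a variable, identification of two variables, and setting a variable to $0$. It is also preserved by the inversion $p(z)\mapsto z^kp(-1/z)$ in a variable of degree at most $k$ \cite{Wagner}. A non-zero quadratic form with non-negative coefficients is stable if and only if it has exactly one positive eigenvalue \cite{COSW}.

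Attach a variable to each half-edge, and let a monomial record the incoming arrows. A vertex is described by
\[
z_1z_2+z_2z_3+z_3z_4+z_4z_1+\cw\,(z_1z_3+z_2z_4).
\]
The eigenvalues of this form are proportional to $2+\cw$, $-\cw$, $-\cw$ and $\cw-2$, so it is stable. Take the product over all vertices. On each edge, identify the two variables. The polynomial becomes $p_0+p_1z+p_2z^2$, where $p_0$, $p_1$ and $p_2$ describe a sink, an ordinary edge and a source. Differentiation shows that $p_1$ and $p_1+p_2z$ are stable. Inversion, differentiation and a second inversion show that $p_0+p_1z$ is stable.

Keep $p_1+p_2z$ at the $x_i$, keep $p_0+p_1z$ at the $y_i$, and keep $p_1$ on the other edges. At a dangling half-edge, fix the arrow by differentiating or by setting $z=0$, unless it is one of the marked positions. The outcome is the stable form
\[
Z(\emptyset)w_1w_2+Z(x_1,x_2,y_1,y_2)z_1z_2+\sum_{i,j=1}^2Z(x_i,y_j)\,z_iw_{3-j}.
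\]
Its determinant is therefore non-positive. If $\alpha_1,\alpha_2,\alpha_3$ are the three numbers in the statement, this reads $\sum_i\alpha_i^4\le2\sum_{i<j}\alpha_i^2\alpha_j^2$. By Heron's formula, this is the claim. \qed

\begin{prop}\label{ladder}
Let $G_s(y)=\langle\Psi_s,\sigma_0^-(T/\Lambda_s)^y\sigma^+_0\Psi_s\rangle$. For $0\le s<n$ and $y\ge1$,
\[
\big|\sqrt{G_{s+1}(y)}-\sqrt{G_s(y)}\big|\le\FF_s\,e^{-\gamma_sy/2}.
\]
\end{prop}

\Proof Take a cylinder running from height $-M$ to height $y+M$, with the same row of arrows $\sigma$, in the sector $s$, at both ends. Let $\sigma'$ be obtained from $\sigma$ by turning one down arrow up. This change is a source $x_2$ at the bottom and a sink $y_2$ at the top. Let $x_1$ and $y_1$ be the vertical edges at $(0,0)$ and $(0,y)$. Divide the three products of Proposition \ref{triangle} by
\[
\Psi_s(\sigma)^2\,\Psi_{s+1}(\sigma')^2\,(\Lambda_s\Lambda_{s+1})^{2M+y}.
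\]
By the Perron--Frobenius theorem, as $M\to\infty$ they tend to $G_{s+1}(y)$, $G_s(y)$ and $\FF_s^2e^{-\gamma_sy}$ respectively. \qed

\section{Analysis of the dependence on the volume}\label{S6}

\subsection{Statement of the result}

\begin{prop}\label{mixing}
There is $r_0$ such that, for all $r\ge r_0$ and all even $L,L'\ge100r$,
\[
\max\big(g_L(r,0),g_L(0,r)\big)\lesssim\min\big(g_{L'}(r,0),g_{L'}(0,r)\big).
\]
\end{prop}

Close both ends of a long cylinder by arcs joining neighbouring columns. The result is a planar four-valent graph. Let $g_L(e,e')$ be the limit of $Z(e,e')/Z(\emptyset)$ as the length tends to infinity, with a source at $e$ and a sink at $e'$. For vertical edges this is the function $g_L(x,y)$. The arguments below are run on such long cylinders, and the limit is understood.

\subsection{Loops and reflections}

\begin{lemma}\label{basic}
One has $0<g_L\le1/2$, with $g_L\gtrsim1$ for adjacent edges. Moving $e$ to an adjacent edge changes $g_L(e,e')$ by a bounded factor. The sequence $g_L(0,y)$ is non-increasing along even $y$. The sequence $g_L(x,0)$ is log-convex along odd $x$, and non-increasing along odd $x\le L/2$.
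\end{lemma}

\Proof I use the mirror representation, as in \cite{Ryan}. Pair the four half-edges at each vertex. Give weight $\cw/2$ to each of the two turning pairings, $1-\cw/2$ to the crossing, and $2$ to each loop. Orienting the loops gives back the six-vertex weights. Thus $2g_L(e,e')$ is the probability that $e$ and $e'$ lie on the same loop. If two edges at a vertex lie on distinct loops, changing the pairing there merges the loops and alters the weight by a bounded factor. This proves the first two sentences.

In particular $\Lambda_1\le\Lambda_0$, and the third sentence follows from the spectral theorem.

Finally, cut the cylinder along two opposite vertical lines through the midpoints of edges. A partition function is the scalar product of the contributions of the two halves. A reflection followed by the reversal of all arrows preserves the weights and exchanges sources and sinks. The Cauchy--Schwarz inequality therefore gives $g_L(j+k+1,0)^2\le g_L(2j+1,0)\,g_L(2k+1,0)$ for $0\le j,k<n$. This proves log-convexity, and monotonicity follows from the symmetry $x\mapsto L-x$. \qed

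\subsection{Level lines}

Colour the faces like a chessboard. Without insertions, the arrows are the gradient of a height function $h$, which changes by $\pm1$ across each edge and is even on black faces. Its additive constant is chosen uniformly modulo $4$. The weight of a vertex is $\cw^{k-1}$, where $k$ is the number of its two diagonals along which $h$ is constant. As $\cw\ge1$, these pair interactions are attractive, and $h$ is stochastically increasing in its boundary values \cite{DKMO}.

Following \cite{Lis,GP,GL}, give a black face the sign $\varsigma=(-1)^{h/2}$. Declare the black diagonal of a vertex open if the two white heights differ, closed if the two black heights differ, and open with probability $1/\cw$ otherwise. Let $\om^\pm$ be the set of open diagonals of sign $\pm$, and $\om=\om^+\cup\om^-$. A \emph{level line} is a path of diagonals across which the white heights differ. It is open and has a constant height. The following four facts concern the measure $\Prob$ without insertions.

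\medskip\noindent\textbf{(a) Factorisation.} An open diagonal has weight $1$, whatever the white heights. Hence the weights factorise across an open circuit, and the heights on one side of it may be reflected about its height.

\medskip\noindent\textbf{(b) Monotonicity.} Condition on $\varsigma$ on a set of faces, and on $\om$ on some diagonals joining them. Then $(\varsigma,\om^+,-\om^-)$ is positively associated and stochastically increasing in the conditioning; see \cite{GL}. Here is the reason. By Euler's formula, the weight of $(\varsigma,\om)$ is proportional to $2^{k(\om)+|\om|}(\cw-1)^j$, where $k(\om)$ counts the clusters and $j$ the closed diagonals with equal signs. Given $\varsigma$, the sets $\om^\pm$ are thus independent FK-Ising configurations on $\{\varsigma=\pm\}$. The weight of $\varsigma$ is the product of two Ising partition functions with edge factors $\cw+\sigma\sigma'$. By Griffiths' inequalities, each is increasing in the edge set, and log-supermodular jointly in the edge set and the wiring. So the FKG and Holley criteria apply to $\varsigma$, and then to $\om^\pm$.

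\medskip\noindent\textbf{(c) Circuits.} Take a square annulus of fixed shape and large size, and condition on $(\varsigma,\om)$ outside it. With probability bounded below, it contains a circuit of $\om^-$ around its hole. Likewise, a rectangle contains a path of $\om^-$ crossing its middle third lengthwise. The same holds for $\om^+$.

The input is the circuit estimate of \cite{DKMO}, valid for $1\le\cw\le2$. Let $\Box_r=[-r,r]^2$. In a domain containing $\Box_{2r}$, with boundary heights bounded by $\ell$, a circuit of faces with $h\ge k$ surrounds $\Box_r$ in $\Box_{2r}$ with probability at least $p(k,\ell)>0$, for all large $r$.

To deduce (c), suppose that all diagonals outside $\Box_{3r}$ lie in $\om^+$, with height $0$. The heights next to the boundary are then bounded, and the estimate applies with $k=4$. Such a circuit forces a closed level line of height $2$ around $\Box_r$, and this line belongs to $\om^-$. By (b), this boundary condition is the least favourable one. Now cover a curve by boundedly many small boxes, use positive association, and take the boundary of the union of the filled circuits.

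\medskip\noindent\textbf{(d) Few crossings.} The probability that a large rectangle of fixed shape is crossed from top to bottom by level lines of $k$ distinct heights tends to $0$ as $k\to\infty$, uniformly in the size. Estimates of this type also appear in \cite{DKLM}.

Indeed, all intermediate even heights then have crossings too, so there are $k$ crossings of alternating signs. Reveal them from left to right, inside a rectangle three times as wide. Suppose that a crossing of $\om^-$ has just been found. By (b), the probability of a further crossing of $\om^+$ increases if everything outside the wide rectangle is put in $\om^+$. The configuration to the left of the last crossing is then irrelevant, and may be put in $\om^-$. Removing this last condition increases the probability again. By (c) it is then at most $1-p$, with $p>0$ fixed, because a lengthwise path of $\om^-$ blocks the crossing. The same holds with the signs exchanged, and (d) follows.

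\subsection{Proof of Proposition \ref{mixing}}

Let $D=\max(g_L(r,0),g_L(0,r))$. Choose vertical edges $e,e'$ realising $D$ inside a box $\Box_r$ centred at a black face. Let $\widetilde\Prob$ be the measure with these two insertions. Outside $\Box_{2r}$ the height is single-valued, so $\varsigma$ and $\om$ are defined there. All circuits below surround $\Box_{2r}$.

\medskip\noindent\emph{Step 1: there are few long level lines under $\widetilde\Prob$.} Let $E_k$ be the event that $\Box_{5r}\setminus\Box_{3r}$ contains level lines of $k$ distinct heights, each of diameter at least $r/2$. Each such line crosses one of a bounded number of small rectangles. So $E_k$ is contained in a bounded union of events $E$ as in (d), each involving $\gtrsim k$ heights.

Each rectangle is separated from $e,e'$ by a horizontal or vertical line through midpoints of edges, at distance between $2r$ and $3r$ from the centre. Let $\theta$ be the reflection in this line. The Cauchy--Schwarz argument of Lemma \ref{basic} gives
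\[
D\,\widetilde\Prob(E)\le\Big(\frac{Z(e,e',\theta e,\theta e')}{Z(\emptyset)}\Big)^{1/2}\Prob(E\cap\theta E)^{1/2}.
\]
By Proposition \ref{triangle}, the first factor on the right is at most $D+\sqrt{g_L(e,\theta e)\,g_L(\theta e',e')}$. This is $\lesssim D$ by Lemma \ref{basic}. Hence $\widetilde\Prob(E)\lesssim\Prob(E)^{1/2}$, and one can fix $k$, independently of $r$ and $L$, so that $\widetilde\Prob(E_k)\le1/2$.

\medskip\noindent\emph{Step 2: an open circuit exists with positive $\widetilde\Prob$-probability.} Let $b$ be the least even number such that $\Box_{4r}\setminus\Box_{3r}$ contains a circuit of black faces with $h\le b$. By planar duality, a path of white faces with $h\ge b-1$ crosses this annulus.

Suppose that $\Box_{5r}\setminus\Box_{4r}$ contains no black circuit with $h\ge b-2k$. Then it is crossed by a white path with $h\le b-2k-1$. For each of the $k$ even heights in between, the level lines of that height separate the two white paths in $\Box_{5r}\setminus\Box_{3r}$, and one of them has diameter at least $r/2$. So $E_k$ occurs.

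With probability at least $1/2$, such a black circuit therefore exists. Condition on the innermost one, $\CC$, and on the arrows inside it. Outside $\CC$ there are no insertions. There, $h$ dominates the height function under $\Prob(\,\cdot\,|\,\CC\text{ open})$, normalised to be $b-2k-2$ on $\CC$. Indeed, the white faces adjacent to $\CC$ have heights at least $b-2k-1$ in the first case and at most $b-2k-1$ in the second, so monotonicity in the boundary values applies.

Under the second measure, (c) provides $k+3$ nested circuits of alternating signs in $\Box_{6r}\setminus\Box_{5r}$, starting with the sign opposite to that of $\CC$, with probability bounded below. Starting from $\CC$, pass repeatedly to the innermost surrounding open circuit of the opposite sign. The height changes by $\pm2$ at each step, and by (a) the signs of these changes are independent and fair. So with probability bounded below, $\Box_{6r}$ contains a black circuit outside $\CC$ with $h\ge b+4$. This event is increasing, so the same bound holds under the conditioned $\widetilde\Prob$.

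A closed level line of height $b+2$ lies between this circuit and the one with $h\le b$. Its sign is $+$ with probability $1/2$. Let $\CC^*$ be the outermost circuit of $\om^+$ in $\Box_{6r}\setminus\Box_{3r}$. It has been shown that $\widetilde\Prob(\CC^*\text{ exists})\gtrsim1$.

\medskip\noindent\emph{Step 3: change of cylinder.} By (a),
\begin{equation}\label{factor}
g_L(e,e')\,\widetilde\Prob(\CC^*\text{ exists})=\sum_\CC\Prob(\CC^*=\CC)\,\mathcal R(\CC).
\end{equation}
Here $\mathcal R(\CC)\ge0$ is the ratio of the partition functions inside the open circuit $\CC$, with and without the insertions. It does not depend on $L$.

Embed $\Box_{8r}$ in the cylinder of circumference $L'$, possibly after a quarter turn, and let $\Prob'$ be the measure on that cylinder. Let $A$ be an event depending on $\Box_{6r}$ which is increasing in the sense of (b). Condition on the outermost circuit of $\om^+$ in $\Box_{8r}\setminus\Box_{7r}$. Then (a), (b) and (c) give
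\[
\Prob'(A)\gtrsim\Prob\big(A\,\big|\,\text{all diagonals outside }\Box_{8r}\text{ lie in }\om^+\big)\ge\Prob(A).
\]
Using $\om^-$, the same holds for decreasing events, also after conditioning on $\CC\subset\om^+$. The event $\CC\subset\om^+$ is increasing and, given it, the event $\CC^*=\CC$ is decreasing. Thus $\Prob(\CC^*=\CC)\lesssim\Prob'(\CC^*=\CC)$.

Apply \eqref{factor} on both cylinders. By Step 2, $D\lesssim g_{L'}(f,f')$, where $f,f'$ is the pair $e,e'$ or its image under the quarter turn. By Lemma \ref{basic}, the two rotated edges may be moved to adjacent vertical ones. This bounds $D$ by a constant times each of $g_{L'}(r,0)$ and $g_{L'}(0,r)$. \qed

\section{Proof of the main theorem}\label{S7}

For large even $r$, put $U(r)=g_{100r}(0,r)$. By Proposition \ref{mixing},
\begin{equation}\label{U}
g_L(r,0)\asymp g_L(0,r)\asymp U(r)\qquad\text{for all }L\ge100r .
\end{equation}

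\emph{Lower bound.} Take $L=100r$. Since $r$ is even, all the terms in the spectral decomposition of $G_0(r)=g_L(0,r)$ are non-negative. By Propositions \ref{gaps} and \ref{FFsize},
\[
U(r)\ge\FF_0^2\,e^{-\gamma_0r}\gtrsim r^{-\eta}.
\]

\emph{Upper bound.} Take $L=200r$. Then $G_0(2r)=U(2r)$, and $G_0(r)\le C_0U(r)$ by \eqref{U}, where $C_0$ depends only on $\zeta$. Choose $M$ such that $C_0e^{-M/200}\le1/4$, and let $S$ be given by Proposition \ref{gaps}. For large $r$, there is $s<S$ with $\gamma_s\ge M/L$. The spectral theorem gives
\[
G_s(2r)\le e^{-\gamma_sr}G_s(r)\le e^{-M/200}G_s(r).
\]
By Propositions \ref{gaps}, \ref{FFsize} and \ref{ladder}, for $y=r$ and $y=2r$,
\[
\big|\sqrt{G_s(y)}-\sqrt{G_0(y)}\big|\le\sum_{j<S}\FF_j\,e^{-\gamma_jy/2}\lesssim r^{-\eta/2}.
\]
Together, these bounds give
\[
\sqrt{U(2r)}\le\tfrac12\sqrt{U(r)}+C\,r^{-\eta/2}.
\]
Since $2^{\eta/2}<2$, iteration yields $U(r)\lesssim r^{-\eta}$ along the powers of $2$. By \eqref{U} and the monotonicity in Lemma \ref{basic}, this holds for all large even $r$.

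\emph{All distances.} Moving an insertion by one site, one obtains $g_L(r,0)\asymp r^{-\eta}$ for all large $r\le L/100$, of either parity. For bounded $r$, this follows directly from Lemma \ref{basic}. Finally, let $L$ be large and let $r\in[L/100,L/2]$ be odd. Choose odd integers $r_1$ and $r_2$ nearest to $L/400$ and $L/200$. Monotonicity and log-convexity give
\[
g_L(r_2,0)\Big(\frac{g_L(r_2,0)}{g_L(r_1,0)}\Big)^{\frac{r-r_2}{r_2-r_1}}\le g_L(r,0)\le g_L(r_2,0),
\]
and both sides are of order $L^{-\eta}$. Even values of $r$ again follow by moving an insertion. \qed

\section{Conclusion}

The transverse correlation of the zero-field XXZ chain has been shown to decay with the Luther--Peschel exponent for $-1/2\le\Delta<1$, without logarithmic corrections and uniformly in the volume. The proof uses the Bethe Ansatz only for finitely many states, all with real roots.

Two parts of the full prediction are not proved here. One is the convergence of $r^\eta|\langle\sigma^x_0\sigma^x_r\rangle|$ to the amplitude of \cite{LZ}. The other is the range $-1<\Delta<-1/2$. The inequalities of Section \ref{S5} remain valid there, but the monotonicity used in Section \ref{S6} and the bound $\|R\|_1\le1/2$ are lost.

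\appendix
\section{A Wiener--Hopf determinant with a vanishing symbol}\label{App}

\begin{lemma}\label{WH}
For an interval $I$ of length $\ell\to\infty$,
\[
\ln\det(1-J_I)=\frac\ell{2\pi}\int_\R\ln(1-\widehat J)+\ln\ell+O(1).
\]
\end{lemma}

\Proof The argument follows Kac \cite{Kac}. Let $S_j$ be the random walk with step density $J$, and let $p_j$ be the density of $S_j$. Let $\rho_k$ be the difference between the maximum and the minimum of $S_0,\dots,S_k$, conditionally on $S_k=0$. Then $\operatorname{tr}J_I^k=p_k(0)\,\E(\ell-\rho_k)_+$, so that
\begin{equation}\label{loop}
\ln\det(1-J_I)=\frac\ell{2\pi}\int_\R\ln(1-\widehat J)+\sum_{k\ge1}\frac{p_k(0)}k\,\E\min(\ell,\rho_k).
\end{equation}
As $p_k(0)\asymp\sup p_k\asymp k^{-1/2}$, the terms with $k>\ell^2$ contribute $O(1)$. For the same reason, each half of the bridge has a bounded density with respect to the free walk. Doob's inequality then gives $\E\rho_k^2\lesssim k$, so $\E(\rho_k-\ell)_+\lesssim k/\ell$. Replacing $\min(\ell,\rho_k)$ by $\rho_k$ for $k\le\ell^2$ thus also costs $O(1)$.

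For exchangeable increments, Kac's identity reads $\E\max_{0\le j\le k}S_j=\sum_{j=1}^k\E S_j^+/j$. It gives
\[
p_k(0)\,\E\rho_k=\sum_{j=1}^{k-1}\frac{k}{j(k-j)}\int_0^\infty x\,p_j(x)\,p_{k-j}(x)\,\dd x .
\]
By the local limit theorem \cite{Petrov}, $p_j$ differs from the Gaussian density of the same variance by $O\big(j^{-1}(1+|x|/\sqrt j)^{-3}\big)$. The integral therefore equals $\sqrt{j(k-j)}/(2\pi k)$, with relative error $O(\min(j,k-j)^{-1/2})$. Hence $p_k(0)\,\E\rho_k=1/2+O(k^{-1/3})$, and the sum in \eqref{loop} is $\ln\ell+O(1)$. \qed

\end{document}
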